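\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,enumerate}
\usepackage[left=2.5cm,right=2.5cm,bottom=2.8cm]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bn}{\mathbf{n}}
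\newcommand{\1}{\mathbf{1}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\divergence}{div}

\title{Singular isoperimetric and min-max hypersurfaces in convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that convexity of the ambient domain does not rule out singularities of free-boundary minimal hypersurfaces. In every sufficiently large dimension we construct a smooth, uniformly convex body in which the only hypersurface of least area bisecting the volume is the Simons cone, or its product with a Euclidean factor. This disproves the regularity conjecture of Sternberg and Zumbrun, already for global minimisers.

The same hypersurface is the one produced by one-parameter min-max. Hence the singular set allowed by the free-boundary theory of Bellettini, Li, Parise and Sarnataro does occur in convex Euclidean domains, both in the interior and on the free boundary.

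The proof rests on a criterion for a minimal hypersurface to be the exact solution of the isoperimetric problem in a convex body of high dimension. As a second application, we construct centrally symmetric convex bodies in which every half-space that misses the isoperimetric hypersurface contains an exponentially small fraction of the volume. The dimension-free form of Jerison's Two Hyperplane Conjecture is therefore false.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K\subset\R^{n+1}$ be a \emph{convex body}, by which we mean a bounded convex open set with smooth boundary. There are two classical ways to divide $K$ by a hypersurface meeting $\partial K$ orthogonally. One can minimise the relative perimeter among sets of prescribed volume, or one can apply min-max to sweepouts of $K$. In both cases the resulting hypersurface is smooth outside a closed set of Hausdorff dimension at most $n-7$. This paper decides whether that set can be non-empty.

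For the isoperimetric problem the dimension bound is due to Gonzalez--Massari--Tamanini \cite{GMT} and Gr\"uter \cite{Gr}. For min-max, the interior theory is that of Pitts \cite{Pi} and Schoen--Simon \cite{SS}. It was carried to the free boundary of convex domains by Gr\"uter--Jost \cite{GJ} and De Lellis--Ramic \cite{DLR}, and to general boundaries in low dimensions by Li--Zhou \cite{LZ}. Recently Bellettini, Li, Parise and Sarnataro \cite{BLPS} proved the free-boundary Schoen--Simon theorem without any convexity assumption, and with it the existence theorem in all dimensions.

The sharpness example in \cite[Remark 1.6]{BLPS} is half of the Simons cone in a half-space. In a bounded convex domain the situation looks different, because the whole boundary of the hypersurface is free to slide, and this tends to destabilise cones. In the ball, isoperimetric hypersurfaces are flat discs or spherical caps \cite{BS}, and so are all stable ones \cite{WX}. Sternberg and Zumbrun \cite{SZ1} proved that volume-constrained local minimisers in strictly convex domains have connected boundary, and conjectured that in convex domains they are smooth in every dimension. They later showed that the Simons cone is a local minimiser in certain \emph{non-convex} domains close to the ball \cite{SZ2}. Singular isoperimetric regions in closed manifolds with specially designed metrics were found by Niu \cite{Ni}. To our knowledge, the convex case has remained open.

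\subsection{Main results}
We call $E\subset K$ a \emph{bisector} of $K$ if $|E|=|K|/2$ and $E$ has the least relative perimeter $\Per(E;K)$ among sets with this volume. Sets that differ by a null set are identified.

\begin{theorem}[Singular bisectors]\label{thm: singular}
Let $j\geq0$ be an integer and let $\varepsilon>0$. For every sufficiently large $k$ there is a uniformly convex body $K\subset\R^k\times\R^k\times\R^j$, with $B_{1-\varepsilon}\subset K\subset B_{1+\varepsilon}$, whose only bisectors are
\[
E=\{(x_1,x_2,w)\in K:\ |x_1|<|x_2|\}
\]
and its complement. The interface $\Sigma=K\cap\{|x_1|=|x_2|\}$ is a free-boundary minimal hypersurface, and it is singular along the $j$-dimensional disc $\overline K\cap(\{0\}\times\{0\}\times\R^j)$.
\end{theorem}

\begin{remark}
The choices $j=0,1$ cover all large dimensions, and for $j\geq1$ the singular set reaches $\partial K$. In particular the Sternberg--Zumbrun conjecture is false. Our argument gives no explicit lower bound for $k$, and it says nothing about the first dimensions in which singularities are conceivable.
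\end{remark}

The same example settles the question for min-max. Here \emph{free-boundary minimal hypersurface} has the meaning of \cite[Theorem 1.8]{BLPS}, so a singular set of dimension at most $n-7$ is allowed. Such a hypersurface is \emph{locally stable} if it is stable in a neighbourhood of each point of $\overline K$. Smooth hypersurfaces and min-max hypersurfaces have this property.

\begin{theorem}[Singular min-max hypersurfaces]\label{thm: minmax}
Let $K$ and $\Sigma$ be as in Theorem \ref{thm: singular}. Every locally stable free-boundary minimal hypersurface $\Gamma$ in $K$ satisfies $\Hcal^n(\Gamma)\geq\Hcal^n(\Sigma)$, with equality only if $\overline\Gamma=\overline\Sigma$. The one-parameter Almgren--Pitts width of $K$ equals $\Hcal^n(\Sigma)$. Consequently, the min-max construction of \cite{LZ,BLPS} yields the singular hypersurface $\Sigma$, with multiplicity one.
\end{theorem}

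Our method also bears on the shape of smooth bisectors. The Two Hyperplane Conjecture of Jerison \cite{Je} predicts that the interface of a bisector is trapped between two parallel hyperplanes. In its dimension-free form, each hyperplane should cut off at least a fixed fraction of the volume, independent of the body and of the dimension. This form is motivated by the Kannan--Lov\'asz--Simonovits conjecture \cite{KLS}. It fails even for centrally symmetric bodies.

\begin{theorem}[Bisectors that are not trapped]\label{thm: hyperplanes}
There is $c>0$ with the following property. For every sufficiently large $n$ there is a centrally symmetric, uniformly convex body $K\subset\R^{n+1}$ whose bisector is unique up to complement and has a smooth interface $\Sigma$, such that
\[
|H\cap K|\leq e^{-cn}|K|\qquad\text{for every half-space $H$ disjoint from $\Sigma$.}
\]
\end{theorem}

This result has no bearing on the conjecture of \cite{KLS} itself.

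\subsection{Ideas of the proof}

\subsubsection{The body must be asymmetric}
Let $\Sigma$ be a free-boundary minimal hypersurface in $K$ with unit normal $\nu$. Summing the second variation of area over the components of $\nu$ gives $-\int_{\partial\Sigma}\mathrm{I\!I}_{\partial K}(\nu,\nu)$, which is negative if $K$ is uniformly convex. If $\int_\Sigma\nu=0$, all these variations preserve volume, and $\Sigma$ cannot be isoperimetric. This classical observation excludes the Simons cone in every uniformly convex body that is symmetric about its vertex.

\subsubsection{Concentration away from the vertex}
Our bodies are invariant under rotations in one or two blocks of $m+1$ coordinates. As $m\to\infty$, their volume concentrates near a single orbit on the boundary, where it looks Gaussian at scale $m^{-1/2}$. We design the body so that the cone is \emph{smooth} along this orbit, and so that its normal there is the unique direction of largest variance. The cone then resembles the optimal hyperplane of a Gaussian measure, while its vertex lies in a region of exponentially small volume.

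The principle that such regions are governed by transport from the bulk of the measure was used by de Dios Pont \cite{dDP} to disprove the hot spots conjecture for convex sets. It motivates our construction.

\subsubsection{Exact minimality}
Asymptotic optimality is not enough, since an arbitrarily small perturbation can remove a singularity. We prove exact minimality in two steps. First, we build a sub-calibration in the sense of De Philippis--Paolini \cite{DPP}. Its divergence has the favourable sign everywhere, including near the vertex, except in a small box around the concentration orbit (Section \ref{sec: calibration}). Second, we absorb the error in this box by a Poincar\'e inequality for sets of finite perimeter, derived from Bobkov's inequality \cite{Bo} (Section \ref{sec: criterion}). This step is in the spirit of Fuglede's argument \cite{Fu}, but it needs no graphical description of the competitor, and so no regularity estimate uniform in the dimension.

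The outcome is a general criterion, Theorem \ref{thm: criterion}. We verify its hypotheses for our two examples in Section \ref{sec: constructions}. Theorem \ref{thm: minmax} is proved in Section \ref{sec: minmax}, which is the only place where we use the results of \cite{BLPS}.

\subsection{Open questions and future directions}

\begin{question}
What is the least dimension in which a convex body has a singular bisector? Is it $8$? Can the singular set have dimension exactly $n-7$?
\end{question}

\begin{question}
Can a centrally symmetric convex body have a singular bisector?
\end{question}

\section{Preliminaries and Notation}

\subsection{Constants}
Throughout, $c$ and $C$ denote positive constants that depend only on the pair $(F,q)$ introduced below. The symbol $o(1)$ denotes a quantity that tends to zero as $m\to\infty$ with all other parameters fixed.

\subsection{Geometric setup}
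Fix $\ell\in\{1,2\}$ and $d\geq1$. We write $\xi=(r_1,\dots,r_\ell,v)\in\R^\ell\times\R^d$, and on the set where all $r_i>0$ we define
\[
g(\xi)=\sum_{i=1}^\ell\log r_i .
\]
The operators $\nabla$, $D^2$ and $\Delta$ act in the variable $\xi$.

For $m\geq2$ let $\R^{n+1}=(\R^{m+1})^\ell\times\R^d$. To a point $x=(x_1,\dots,x_\ell,v)$ we associate $\xi=(|x_1|,\dots,|x_\ell|,v)$. In this way functions and vector fields of $\xi$ are regarded as defined on $\R^{n+1}$. Lebesgue measure is the product of $e^{mg}d\xi$ with the standard measure on $(\mathbb S^m)^\ell$, and
\begin{equation}\label{eq: divergence}
\divergence V=\divergence_\xi V+m\,\nabla g\cdot V .
\end{equation}

\begin{definition}[Admissible pair]
Let $F,q$ be smooth functions on $\overline B_2\subset\R^\ell\times\R^d$ that are even in each $r_i$. Set $\varrho=|\nabla q|$. The pair $(F,q)$ is \emph{admissible} if the following hold.
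\begin{enumerate}[(H1)]
\item $D^2F>0$, and $Q=\{F<0\}$ has closure in $B_2$. There is a point $P\in\partial Q$ with $r_i(P)=1$ for all $i$, $q(P)=0$ and $\nabla F(P)=\nabla g(P)$.
\item $\nabla q\cdot\nabla g=0$, and $\nabla q\cdot\nabla F=\beta q$ for a bounded function $\beta$ that is smooth near $P$.
\item One of the following holds:
\begin{enumerate}[(a)]
\item $\varrho>0$ everywhere, and $\{q=0\}$ is a minimal hypersurface of $\R^{\ell+d}$;
\item $\ell=2$, $q=\frac12(r_1^2-r_2^2)+v_1v_2$, and $F=\frac12|\xi|^2-1$ on $\{\varrho\leq\frac12\}$.
\end{enumerate}
\item $\lambda:=\beta(P)<1$, and $D^2(F-g)(P)[e,e]\geq|e|^2$ for all $e$ orthogonal to $\nabla F(P)$ and $\nabla q(P)$.
\item Some isometry of $\{r_1,\dots,r_\ell>0\}$ preserves $F$ and $g$ and changes the sign of $q$.
\end{enumerate}
\end{definition}

Given an admissible pair, we define the following subsets of $\R^{n+1}$:
\[
K_m=\{F<0\},\qquad E_m=K_m\cap\{q<0\},\qquad \Sigma_m=K_m\cap\{q=0\}.
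\]
Since $F$ is even in each $r_i$, it is smooth as a function of $x$. The eigenvalues of its Hessian in $x$ are those of $D^2F$ together with $\partial_{r_i}F/r_i\geq c$. Hence $K_m$ is a uniformly convex body, with bounds independent of $m$. By \eqref{eq: divergence}, (H2) and (H3), $\Sigma_m$ is minimal and meets $\partial K_m$ orthogonally, with unit normal $N=\nabla q/\varrho$. By (H5), $|E_m|=|K_m|/2$.

\begin{theorem}[Criterion for bisectors]\label{thm: criterion}
Let $(F,q)$ be admissible. For all sufficiently large $m$, the only bisectors of $K_m$ are $E_m$ and its complement.
\end{theorem}

We record some consequences of the hypotheses. The function $F-g$ is uniformly convex, and it vanishes at $P$ together with its gradient. Using also the concavity of $g$, we obtain on $Q\cap\{r_i>0\}$
\begin{equation}\label{eq: convexity}
g\leq F-c|\xi-P|^2,\qquad \nabla g\cdot(P-\xi)\geq-g\geq c|\xi-P|^2,\qquad\nabla g\cdot\nabla F\geq c .
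\end{equation}
Uniform convexity of $F$ gives
\begin{equation}\label{eq: convexity boundary}
\nabla F\cdot(\xi-P)\geq c|\xi-P|^2\qquad\text{on }\partial Q.
\end{equation}
Let $\be=N(P)$, which is orthogonal to $\nabla F(P)$ by (H2). Differentiating $\nabla q\cdot\nabla(F-g)=\beta q$ at $P$ gives
\begin{equation}\label{eq: eigenvector}
D^2(F-g)(P)\,\be=\lambda\be,
\end{equation}
and in particular $\lambda>0$. Finally,
\begin{equation}\label{eq: q}
|q|\leq C\varrho^2,\qquad \bigl|\varrho^2\Delta q-D^2q(\nabla q,\nabla q)\bigr|\leq C|q| .
\end{equation}
In case (a) the second expression vanishes on $\{q=0\}$ by minimality. In case (b) we have $\varrho^2=r_1^2+r_2^2+v_1^2+v_2^2$, $|q|\leq\varrho^2/2$, $\Delta q=0$ and $D^2q(\nabla q,\nabla q)=2q$.

\subsection{Bobkov's inequality}
Let $I\colon[0,1]\to[0,\infty)$ be the Gaussian isoperimetric profile. It satisfies $I''=-1/I$, its maximum is $I_0=I(\frac12)=(2\pi)^{-1/2}$, and $I(t)/t\to\infty$ as $t\to0$. A Riemannian manifold with a probability measure satisfies $B(\alpha)$ if
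\begin{equation}\label{eq: Bobkov}
I\Bigl(\int f\Bigr)\leq\int\sqrt{I(f)^2+\alpha^{-1}|\nabla f|^2}
\end{equation}
for all Lipschitz functions $f$ with values in $[0,1]$. By approximation this extends to functions of bounded variation. In particular, a set of measure $t$ has perimeter at least $\sqrt\alpha\,I(t)$.

We use the following facts \cite{Bo,BL,BM}.
\begin{itemize}
\item The Gaussian measure on $\R$ with variance $1/\alpha$ satisfies $B(\alpha)$.
\item The round $m$-sphere of radius $\sqrt m$ satisfies $B(1-1/m)$.
\item Inequality \eqref{eq: Bobkov} passes to products, where the gradient in each factor keeps the constant of that factor.
\item The image of a space satisfying $B(\alpha)$ under an $L$-Lipschitz map satisfies $B(\alpha/L^2)$.
\end{itemize}
The monotone transport map shows that a Gaussian measure conditioned to a symmetric interval is a $1$-Lipschitz image of that Gaussian. It also shows that a measure with positive continuous density on a compact interval is a Lipschitz image of a Gaussian.

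\subsection{The Gaussian model}
We normalise volume and perimeter in $K_m$ by
\[
\mu(E)=\frac{|E|}{|K_m|},\qquad\Pcal(E)=\frac{\Per(E;K_m)}{\sqrt m\,|K_m|},
\]
and we write $\Pcal_E$ for the corresponding perimeter measure. Thus $\Pcal$ is the perimeter for the measure $\mu$ and the metric $m|dx|^2$.

Let $e_1,\dots,e_{\ell+d-2}$ be an orthonormal basis of $\{\nabla F(P),\be\}^\perp$ that diagonalises the restriction of the form $D^2(F-g)(P)$. The diagonal entries $\lambda_i$ are at least $1$ by (H4). Near $P$ we use the coordinates
\[
\sigma=\frac{\sqrt m\,q}{\varrho(P)},\qquad u_i=\sqrt m\,(\xi-P)\cdot e_i,\qquad\zeta=-mF .
\]
Fix $T\geq1$. For large $m$ these coordinates and the directions $x_i/|x_i|$ identify an open subset of $K_m$ with
\[
\Ccal_T=(-T,T)\times Y_T,\qquad Y_T=(-T,T)^{\ell+d-2}\times(0,T)\times(\mathbb S^m)^\ell .
\]

Let $\gamma_T(\sigma)\,d\sigma$ be the probability measure on $(-T,T)$ proportional to $e^{-\lambda\sigma^2/2}d\sigma$. Let $\omega$ be the probability measure on $Y_T$ with density proportional to $\exp(-\frac12\sum\lambda_iu_i^2-\zeta)$. Set $\mu_0=\gamma_T\,d\sigma\otimes\omega$. The \emph{model metric} on $\Ccal_T$ is
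\[
d\sigma^2+|du|^2+\tau_T^2\,d\zeta^2+h_m,
\]
where $h_m$ is the product metric of $\ell$ spheres of radius $\sqrt m$. The constant $\tau_T>0$ is chosen so small that the $\zeta$-factor satisfies $B(1)$. Then $Y_T$ satisfies $B(1-1/m)$, and the $\sigma$-factor satisfies $B(\lambda)$.

On $\Ccal_T$ we have, as quadratic forms,
\begin{equation}\label{eq: metric}
m|dx|^2=(1+o(1))\Bigl(d\sigma^2+|du|^2+\frac{d\zeta^2}{m|\nabla F(P)|^2}+h_m\Bigr).
\end{equation}
Hence the model norm of any covector is at most $1+o(1)$ times its norm in the metric $m|dx|^2$.

\begin{lemma}\label{lemma: Laplace}
There are constants $c_T\to1$ and $\varepsilon_T\to0$, as $T\to\infty$, such that the following hold.
\begin{enumerate}[(i)]
\item $d\mu=(c_T+o(1))\,d\mu_0$ on $\Ccal_T$, and $\mu(K_m\setminus\Ccal_T)\leq\varepsilon_T+o(1)$.
\item $\mu\bigl(\{\sqrt m|q|<a\}\setminus\Ccal_T\bigr)\leq(\varepsilon_T+o(1))\,a$, uniformly in $a>0$.
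\item $\Pcal(E_m)\to\sqrt\lambda\,I_0$ as $m\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
On bounded sets of the coordinates $(\sigma,u,\zeta)$ we have $\sqrt m(\xi-P)\to\sigma\be+\sum u_ie_i$. By Taylor's formula and \eqref{eq: eigenvector},
\[
mg=-\zeta-m(F-g)\longrightarrow-\zeta-\tfrac12\Bigl(\lambda\sigma^2+\sum\lambda_iu_i^2\Bigr)
\]
uniformly on such sets.

In a fixed neighbourhood of $P$, \eqref{eq: convexity} gives $e^{mg}\leq\exp(-\zeta-c\sigma^2-c|u|^2)$. There $d\xi$ is a constant multiple of $d\sigma\,du\,d\zeta$, up to a bounded factor that tends to $1$ on bounded sets of the coordinates.

Outside this neighbourhood $e^{mg}\leq e^{-cm}$, while $\int_{Q\cap\{r_i>0\}}e^{mg}d\xi$ is comparable to a power of $m$. In both cases of (H3), the set $Q\cap\{q=0\}$ has finite area and $|Q\cap\{|q|<a\}|\leq Ca$. All three statements now follow by dominated convergence. For (ii) with $a\geq1$, use (i).
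\end{proof}

\section{The sub-calibration}\label{sec: calibration}

In this section $(F,q)$ is admissible. For $R\geq1$ let
\[
\Bcal=\bigl\{x\in K_m:\ |\xi-P|<2R/\sqrt m,\ \ -F<2R/m\bigr\}.
\]

\begin{lemma}\label{lemma: field}
Let $\eta\in(0,1)$ and $s_0=\eta/8$. There are $\kappa\in(0,1)$ and $R\geq1$ such that, for all large $m$, there are a vector field $Z$ and a function $\delta\geq0$ with the following properties. They are defined on the part of $\overline K_m$ where all $x_i\neq0$. The field $Z$ is smooth there, and $\divergence Z$ is integrable.
\begin{enumerate}[(i)]
\item $|Z|^2=1-\kappa^2\delta^2$, $Z=N$ on $\Sigma_m$, and $\delta\geq c\min\{\sqrt m|q|,1\}$.
\item $\sgn(q)\,Z\cdot\nabla F\leq0$ on $\partial K_m$.
\item $\sgn(q)\divergence Z\geq-(\lambda+\eta)\sqrt m\,\delta$ in $\Bcal$, and $\sgn(q)\divergence Z\geq\sqrt m\,\delta$ in $K_m\setminus\Bcal$.
\item For fixed $T$ and large $m$, on $\Ccal_T\cap\{|\sigma|<s_0\}$ we have $\delta\leq(1+\eta)|\sigma|$ and $|Z-N|\leq\eta\kappa\delta$.
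\end{enumerate}
\end{lemma}

\begin{proof}
\textit{Step 1: Definition of $Z$.}
Let $\chi_1$ be a cutoff that equals $1$ near $P$ and is supported in a small neighbourhood of $P$. Let $\chi_2$ equal $1$ on $[0,\frac14]$ and $0$ on $[\frac12,\infty)$. Set
\[
\psi_0=-\chi_1\frac{\beta F}{|\nabla F|^2}+\frac12\chi_2(\varrho)\log\varrho,
\]
omitting the last term in case (a). In case (b) we have $\nabla g\cdot\nabla\log\varrho=2\varrho^{-2}$, and $\nabla F\cdot\nabla\log\varrho=1$ where $\varrho\leq\frac12$. Therefore, in both cases,
\begin{equation}\label{eq: psi0}
|\nabla\psi_0|^2+|D^2\psi_0|\leq C\varrho^{-2},\qquad\nabla g\cdot\nabla\psi_0\geq\varrho^{-2}-C,\qquad(\nabla g\cdot\nabla\psi_0)(P)=-\lambda .
\end{equation}
Moreover $\beta+\nabla F\cdot\nabla\psi_0$ is bounded on $\partial Q$, and it vanishes on $\partial Q$ near $P$.

Choose smooth non-decreasing functions $\varphi_1,\varphi_2$ that vanish on $(-\infty,1]$ and satisfy $t\varphi_1'(t)=\varphi_2'(t)=1$ for $t\geq2$. For $A\geq1$ define
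\[
\psi_1=-A\,\varphi_1\Bigl(\frac{\sqrt m\,|\xi-P|}{R}\Bigr)-\frac{AR}{m}\,\varphi_2\Bigl(\frac{-mF}{R}\Bigr),\qquad\psi=\psi_0+\psi_1 .
\]
Then
\begin{equation}\label{eq: psi1}
\frac{|\nabla\psi_1|}{\sqrt m}\leq\frac{CA}{R}+o(1),\qquad\frac{|D^2\psi_1|}{m}\leq\frac{CA}{R}+o(1).
\end{equation}
We shall choose first $A$ large, then $\kappa$ small, and then $R$ large. We require in particular that $CA/R\leq\eta\kappa/16$ in \eqref{eq: psi1}. Put $M=\kappa\sqrt m$ and
\[
p=\nabla q+q\nabla\psi,\qquad W=\sqrt{|p|^2+M^2q^2},\qquad Z=\frac pW,\qquad\delta=\frac{\sqrt m\,|q|}{W}.
\]

In case (b), where $\varrho\leq\frac14$, we have $|q\nabla\psi_0|\leq\varrho/4$. Elsewhere $\nabla\psi_0$ is bounded. Hence $|q\nabla\psi|\leq\varrho/4+M|q|/2$ for large $m$, and so
\begin{equation}\label{eq: W}
\varrho/2\leq W\leq2(\varrho+M|q|).
\end{equation}
This proves (i).

\textit{Step 2: The boundary condition.}
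On $\partial K_m$ we have $Z\cdot\nabla F=qW^{-1}(\beta+\nabla F\cdot\nabla\psi)$, and the term of $\psi_1$ containing $\varphi_2$ vanishes near $\partial K_m$. By \eqref{eq: convexity boundary}, $\nabla F\cdot\nabla\psi_1\leq0$ on $\partial Q$, and $\nabla F\cdot\nabla\psi_1\leq-cA$ where $|\xi-P|\geq2R/\sqrt m$. On the rest of $\partial Q$ we have $\beta+\nabla F\cdot\nabla\psi_0=0$ for large $m$. Thus (ii) holds if $A$ is large.

\textit{Step 3: The divergence.}
We have $\divergence_\xi p=\Delta q+\nabla q\cdot\nabla\psi+q\Delta\psi$ and
\[
W\,p\cdot\nabla W=D^2q(p,p)+(\nabla q\cdot p)(\nabla\psi\cdot p)+qD^2\psi(p,p)+M^2q\,\nabla q\cdot p .
\]
Substituting $\nabla q=p-q\nabla\psi$ and collecting terms gives
\begin{align*}
W^3\divergence_\xi Z={}&\bigl[W^2\Delta q-D^2q(p,p)\bigr]-q\bigl[|p|^2|\nabla\psi|^2-(\nabla\psi\cdot p)^2\bigr]\\
&+q\bigl[W^2\Delta\psi-D^2\psi(p,p)\bigr]-M^2q\varrho^2 .
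\end{align*}
By \eqref{eq: q}, the first bracket is bounded in absolute value by
\[
C\bigl(|q|+|q|\varrho|\nabla\psi|+q^2|\nabla\psi|^2+M^2q^2\bigr).
\]
Using \eqref{eq: W}, $|q|\leq C\varrho^2$ and $M|q|\leq W$, we conclude that
\[
|\divergence_\xi Z|\leq C\frac{|q|}{W}\Bigl(\varrho^{-2}+|\nabla\psi|^2+|D^2\psi|+\frac M\varrho+M^2\Bigr).
\]
Note that $M/\varrho+M^2\leq2\kappa m+\varrho^{-2}$. By (H2), $\nabla g\cdot p=q\,\nabla g\cdot\nabla\psi$. Together with \eqref{eq: divergence}, \eqref{eq: psi0} and \eqref{eq: psi1}, this shows that $\divergence Z$ is integrable and that, where $q\neq0$,
\begin{equation}\label{eq: potential}
\frac{\sgn(q)\divergence Z}{\sqrt m\,\delta}\geq\nabla g\cdot\nabla\psi-C\Bigl(\kappa+\frac{A^2}{R}+\frac1{m\varrho^2}\Bigr)-o(1).
\end{equation}

With $t=\sqrt m|\xi-P|/R$ we have
\[
\nabla g\cdot\nabla\psi_1=A\,t\varphi_1'(t)\,\frac{\nabla g\cdot(P-\xi)}{|\xi-P|^2}+A\,\varphi_2'\,\nabla g\cdot\nabla F .
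\]
By \eqref{eq: convexity}, this is non-negative everywhere and at least $cA$ outside $\Bcal$. Hence \eqref{eq: psi0} gives
\[
\nabla g\cdot\nabla\psi\geq-\lambda-o(1)\ \text{ in }\Bcal,\qquad \nabla g\cdot\nabla\psi\geq\varrho^{-2}-C+cA\ \text{ outside }\Bcal .
\]
Fix $A$ so that $cA-C\geq2$ and Step 2 applies. Then choose $\kappa$ and $R$ so that $C(\kappa+A^2/R)\leq\eta/2$ in \eqref{eq: potential}. Since $\varrho\geq c$ in $\Bcal$, (iii) follows for large $m$.

\textit{Step 4: Proof of (iv).}
On $\Ccal_T$ we have $|\nabla\psi|\leq\frac18\eta\kappa\sqrt m$ for large $m$, so $|q\nabla\psi|\leq\frac18\eta\kappa\delta W$. Also $0\leq W-|p|\leq\kappa^2\delta^2W$. If $|\sigma|<s_0$, then $\delta\leq3s_0$ by \eqref{eq: W}. Hence
\[
|Z-N|\leq\frac{|W-\varrho|}{W}+\frac{|q\nabla\psi|}{W}\leq\frac14\eta\kappa\delta+\kappa^2\delta^2\leq\eta\kappa\delta .
\]
The same bound gives $\varrho/W\leq1+\eta\kappa\delta\leq1+\frac38\eta$. Therefore $\delta=(1+o(1))|\sigma|\varrho/W\leq(1+\eta)|\sigma|$.
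\end{proof}

From now on we fix $\eta$, take $\kappa,R,Z,\delta$ from Lemma \ref{lemma: field}, and choose $T$ so large that
\[
\Bcal\subset\Ccal_T\ \text{ for large }m,\qquad \varepsilon_T\leq\eta/2,\qquad|c_T-1|\leq\eta/2 .
\]
For a set $E\subset K_m$ of finite perimeter, with outer normal $\nu_E$, put $D=E\triangle E_m$ and
\[
\Ecal=\int(1-Z\cdot\nu_E)\,d\Pcal_E,\qquad\Ncal=\int_{D\cap\Ccal_T}\delta\,d\mu,\qquad\Gcal=\int_{D\setminus\Ccal_T}\delta\,d\mu .
\]
By Lemma \ref{lemma: field}(i),
\begin{equation}\label{eq: excess}
1-Z\cdot\nu_E=\tfrac12|Z-\nu_E|^2+\tfrac12\kappa^2\delta^2 .
\end{equation}

\begin{corollary}\label{cor: deficit}
For large $m$, every set $E\subset K_m$ of finite perimeter satisfies
\[
\Pcal(E)-\Pcal(E_m)\geq\Ecal+\Gcal-(\lambda+\eta)\Ncal .
\]
\end{corollary}

\begin{proof}
The field $Z$ is bounded, has integrable divergence, and is smooth outside a union of subspaces of codimension $m+1\geq3$. Cutting off near these subspaces shows that the Gauss--Green formula holds for $Z$. Applying it to $E$ and $E_m$ gives
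\begin{align*}
\Per(E;K_m)-\Per(E_m;K_m)={}&\int_{\partial^*E\cap K_m}(1-Z\cdot\nu_E)+\int_{K_m}(\1_E-\1_{E_m})\divergence Z\\
&-\int_{\partial K_m}(\1_E-\1_{E_m})\frac{Z\cdot\nabla F}{|\nabla F|}.
\end{align*}
Since $\1_E-\1_{E_m}=\sgn(q)\1_D$, the claim follows from Lemma \ref{lemma: field}(ii) and (iii).
\end{proof}

\section{The criterion for bisectors}\label{sec: criterion}

\subsection{Convergence in measure}

\begin{proposition}\label{prop: convergence}
Let $E=E^{(m)}\subset K_m$ satisfy $\mu(E)=\frac12$ and $\Pcal(E)\leq\Pcal(E_m)$, along a sequence $m\to\infty$. After passing to a subsequence, and replacing $E$ by its complement if necessary, $\mu(E\triangle E_m)\to0$.
\end{proposition}

\begin{proof}
In this proof only, we let $T=T(m)\to\infty$ so slowly that the errors in Lemma \ref{lemma: Laplace} and \eqref{eq: metric} still tend to zero. Let $\Pcal_0$ be the perimeter measure of $E\cap\Ccal_T$ in the model, and let $(\nu_\sigma,\nu_Y)$ be its unit normal. Then
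\[
\mu_0(E)\to\tfrac12,\qquad\Pcal_0(\Ccal_T)\leq\sqrt\lambda\,I_0+o(1).
\]
Bobkov's inequality on the product $(-T,T)\times Y_T$ gives
\[
\int\sqrt{\nu_\sigma^2+\frac{\lambda m}{m-1}|\nu_Y|^2}\ d\Pcal_0\geq\sqrt\lambda\,I(\mu_0(E))=\sqrt\lambda\,I_0-o(1).
\]
Since $\lambda<1$, it follows that $\int|\nu_Y|^2d\Pcal_0\to0$, and hence that $\int|\nu_Y|\,d\Pcal_0\to0$.

Let $\vartheta(\sigma)=\omega(\{y:(\sigma,y)\in E\})$. Slicing in each variable, and using the isoperimetric inequality of $Y_T$, we get
\[
\int\min\{\vartheta,1-\vartheta\}\,\gamma_T\,d\sigma\leq C\int|\nu_Y|\,d\Pcal_0\to0,\qquad\int\gamma_T\,|D\vartheta|\leq\sqrt\lambda\,I_0+o(1).
\]
Thus a subsequence of $\vartheta$ converges in $L^1_{\mathrm{loc}}(\R)$ to the indicator function of a set $J$. For the Gaussian measure of variance $1/\lambda$, the set $J$ has measure $\frac12$ and perimeter at most $\sqrt\lambda I_0$. By the equality case of the one-dimensional Gaussian isoperimetric inequality, $J$ is $(-\infty,0)$ or $(0,\infty)$. Since $\mu_0(E\triangle(J\times Y_T))=\int|\vartheta-\1_J|\gamma_T\,d\sigma\to0$, the claim follows.
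\end{proof}

\subsection{A Poincar\'e inequality for sets}
We return to the fixed parameters of Section \ref{sec: calibration}. The constants $C$ below do not depend on $\eta$.

\begin{proposition}\label{prop: Poincare}
Suppose that $\eta$ is sufficiently small. Let $E=E^{(m)}\subset K_m$ be sets of finite perimeter with $\mu(E)=\frac12$ and $\mu(D)\to0$. Then, for large $m$,
\[
\Ncal\leq(1+C\eta)(\Ecal+\Gcal).
\]
\end{proposition}

\begin{proof}
Let $S=(-s_0,s_0)\times Y_T$ and $b=c_T\gamma_T(0)$, so that $c\leq b\leq C$. By Lemma \ref{lemma: Laplace}(i),
\begin{equation}\label{eq: slab measure}
d\mu=(1+O(\eta))\,b\,d\sigma\,d\omega\qquad\text{on }S.
\end{equation}
On $S$ we use the model metric and the measure $d\sigma\,d\omega$. Define the excess and the height function of $E$ by
\[
\Xcal=|D\1_E|(S)+D_\sigma\1_E(S),\qquad h(y)=\int_{-s_0}^{s_0}\1_E(\sigma,y)\,d\sigma-s_0 .
\]
Then $h\in BV(Y_T)$ and $|h|\leq s_0$.

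\textit{Step 1: $b\Xcal\leq(1+C\eta)\Ecal$.}
At a point of $\partial^*E\cap S$, let $\theta$ be the angle between $\nu_E$ and $N$. Regard $\nu_E$ as a unit covector for the metric $m|dx|^2$, with components $(\nu_\sigma,\nu_Y)$ in our coordinates.

The coordinate directions along $Y_T$ are exactly tangent to the level sets of $q$. By \eqref{eq: metric} it follows that $|\nu_Y|\leq(1+o(1))\sin\theta$ in the model norm. Also $\nu_\sigma=\cos\theta+o(1)$. Hence
\[
\sqrt{\nu_\sigma^2+|\nu_Y|^2}-\nu_\sigma\leq(1+o(1))(1-\cos\theta),
\]
uniformly in $\theta$. For $\theta\leq\pi/3$ this is seen by writing the left side as $|\nu_Y|^2/(\sqrt{\nu_\sigma^2+|\nu_Y|^2}+\nu_\sigma)$, and for larger $\theta$ it is clear.

By Lemma \ref{lemma: field}(iv), the Cauchy--Schwarz inequality and \eqref{eq: excess},
\[
1-\cos\theta=\tfrac12|N-\nu_E|^2\leq\tfrac12\bigl(|Z-\nu_E|+\eta\kappa\delta\bigr)^2\leq(1+\eta^2)(1-Z\cdot\nu_E).
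\]
Integrating and using \eqref{eq: slab measure} proves the claim.

\textit{Step 2: The part of $D$ inside $S$.}
For almost every $y$, the slice $E_y\cap(-s_0,s_0)$ is a finite union of intervals. If its indicator function has no upward jump, then the slice is $(-s_0,h(y))$, and the integral of $|\sigma|$ over the corresponding slice of $D$ is $h(y)^2/2$. The set of $y$ for which there is an upward jump has measure at most $(D_\sigma\1_E)^+(S)\leq\Xcal$. Therefore
\begin{equation}\label{eq: moment}
\int_{D\cap S}|\sigma|\,d\sigma\,d\omega\leq\frac12\int h^2\,d\omega+s_0^2\,\Xcal .
\end{equation}

Next let $k(y)\in\{-1,0,1\}$ be the trace of $\1_E$ at $(-s_0,y)$ minus its trace at $(s_0,y)$, so that $D_\sigma\1_E(S)=-\int k\,d\omega$. Let $a$ be a continuous function and $V$ a continuous vector field on $Y_T$ with $a^2+|V|^2\leq1$. Testing $D\1_E$ with $(-a,V)$ gives
\[
\Xcal\geq\int(a-1)k\,d\omega+\int V\cdot Dh\geq\int(a-1)\,d\omega+\int V\cdot Dh ,
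\]
because $a\leq1$ and $k\leq1$. Taking the supremum over $(a,V)$,
\begin{equation}\label{eq: area of h}
\int\bigl(\sqrt{1+|Dh|^2}-1\bigr)\,d\omega\leq\Xcal .
\end{equation}

Now apply \eqref{eq: Bobkov} on $Y_T$ to $f=\frac12+I_0h$. Since $I''\leq-1/I_0$,
\[
I\Bigl(\int f\Bigr)-\int I(f)\geq\frac{I_0}{2}\Var_\omega(h).
\]
Since $(1-\eta)I_0\leq I(f)\leq I_0$,
\[
\sqrt{I(f)^2+\tfrac{m}{m-1}I_0^2t^2}-I(f)\leq(1+C\eta)I_0\bigl(\sqrt{1+t^2}-1\bigr)\qquad\text{for all }t\geq0 .
\]
Together with \eqref{eq: area of h} these give $\frac12\Var_\omega(h)\leq(1+C\eta)\Xcal$. We combine this with \eqref{eq: moment}, \eqref{eq: slab measure}, Lemma \ref{lemma: field}(iv) and Step 1 to obtain
\begin{equation}\label{eq: near}
\int_{D\cap S}\delta\,d\mu\leq(1+C\eta)\Ecal+C\Bigl(\int h\,d\omega\Bigr)^2 .
\end{equation}

\textit{Step 3: The part of $D$ in $\Ccal_T\setminus S$.}
Let $\chi(\sigma)$ be a cutoff that vanishes for $|\sigma|\leq s_0/2$ and equals $1$ for $|\sigma|\geq s_0$. Set $f=\chi\1_D$ on $\Ccal_T$. On $\{|\sigma|\geq s_0/2\}$ the function $\delta$ is bounded below, and the boundaries of $D$ and $E$ coincide. By \eqref{eq: excess}, the total variation of $f$ in the model is at most $C_\eta(\Ecal+\Ncal)$, where $C_\eta$ does not depend on $m$.

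Every superlevel set of $f$ has measure at most $t_m:=\mu_0(D\cap\Ccal_T)\to0$. The model satisfies $B(\lambda)$, and $I$ is concave. By the coarea formula, the total variation of $f$ is therefore at least $\sqrt\lambda\,t_m^{-1}I(t_m)\int f\,d\mu_0$. As $I(t_m)/t_m\to\infty$ and $\delta\leq1/\kappa$, we conclude that
\begin{equation}\label{eq: far}
\mu\bigl((D\cap\Ccal_T)\setminus S\bigr)+\int_{(D\cap\Ccal_T)\setminus S}\delta\,d\mu\leq o(1)(\Ecal+\Ncal).
\end{equation}

\textit{Step 4: The mean of $h$.}
Suppose that a set $G$ satisfies $\mu(G\cap\{\delta<a\})\leq\alpha a$ for all $a>0$. Then $\mu(G)\leq\alpha a+a^{-1}\int_G\delta\,d\mu$, and optimising in $a$ gives $\mu(G)^2\leq4\alpha\int_G\delta\,d\mu$.

By Lemma \ref{lemma: field}(i) and \eqref{eq: slab measure}, this applies to $D\cap S$ with $\alpha=C$. By Lemma \ref{lemma: field}(i) and Lemma \ref{lemma: Laplace}(i), (ii), it applies to $D\setminus\Ccal_T$ with $\alpha=C\eta$. Hence
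\[
\mu(D\cap S)^2\leq C\Ncal,\qquad\mu(D\setminus\Ccal_T)^2\leq C\eta\,\Gcal .
\]
The volume constraint says that $\int_D\sgn(q)\,d\mu=0$. By \eqref{eq: slab measure},
\[
b\Bigl|\int h\,d\omega\Bigr|\leq C\eta\,\mu(D\cap S)+\mu\bigl((D\cap\Ccal_T)\setminus S\bigr)+\mu(D\setminus\Ccal_T).
\]
The middle term is at most $1$, so its square is also bounded by \eqref{eq: far}. Thus $(\int h\,d\omega)^2\leq C\eta(\Ecal+\Ncal+\Gcal)$ for large $m$.

Adding \eqref{eq: near} and \eqref{eq: far} now yields
\[
\Ncal\leq(1+C\eta)\Ecal+C\eta(\Ncal+\Gcal),
\]
which proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{thm: criterion}}
Since $\lambda<1$, we can fix $\eta$ so small that $(\lambda+\eta)(1+C\eta)<1$, where $C$ is the constant of Proposition \ref{prop: Poincare}. Suppose that for infinitely many $m$ there is a set $E$, different from $E_m$ and from its complement, with $\mu(E)=\frac12$ and $\Pcal(E)\leq\Pcal(E_m)$. By Proposition \ref{prop: convergence} we may assume that $\mu(D)\to0$. Corollary \ref{cor: deficit} and Proposition \ref{prop: Poincare} give, for large $m$,
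\[
\Ecal+\Gcal\leq(\lambda+\eta)\Ncal\leq(\lambda+\eta)(1+C\eta)(\Ecal+\Gcal).
\]
Hence $\Ecal=\Gcal=\Ncal=0$. Since $\delta>0$ where $q\neq0$, the set $D$ is null. This is a contradiction. \qed

\section{Two admissible pairs}\label{sec: constructions}

\subsection{Proof of Theorem \ref{thm: singular}}
Take $\ell=2$ and $v=(t,z,w)\in\R\times\R\times\R^j$. Let
\[
q=\tfrac12(r_1^2-r_2^2)+tz,\qquad\text{so that}\quad\nabla q=(r_1,-r_2,z,t,0).
\]
Then $\nabla q\cdot\nabla g=0$. We shall choose $F$ invariant under $(r_1,r_2,t,z,w)\mapsto(r_2,r_1,t,-z,w)$. This map changes the sign of $q$, so (H5) will hold.

\textit{Step 1: Moving the concentration point.}
Let $F_0=\frac12|\xi|^2-1$, for which $\nabla q\cdot\nabla F_0=2q$. Let $\chi(\varrho)$ be a cutoff that vanishes for $\varrho\leq\frac12$ and equals $1$ for $\varrho\geq1$. For small $L>0$ set
\[
f=\chi(\varrho)\bigl(\tfrac12L^2-Lt\bigr),\qquad F_1=F_0+f-q\,\frac{\nabla q\cdot\nabla f}{\varrho^2}.
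\]
The function $F_1$ has the required symmetries, and $\nabla q\cdot\nabla F_1=0$ on $\{q=0\}$. It is $O(L)$-close to $F_0$ in $C^2(\overline B_2)$, so $D^2F_1>0$.

Let $P=(1,1,L,0,0)$ and $\varrho_0^2=\varrho(P)^2=2+L^2$. Near $P$,
\[
F_1=\tfrac12|\xi-Le_t|^2-1+\frac{Lqz}{\varrho^2}.
\]
Hence $F_1(P)=q(P)=0$ and $\nabla F_1(P)=(1,1,0,0,0)=\nabla g(P)$. Put
\[
a=\frac{(1,-1,0,0,0)}{\sqrt2},\qquad\be=\frac{\sqrt2\,a+Le_z}{\varrho_0},\qquad\be'=\frac{\sqrt2\,e_z-La}{\varrho_0}.
\]
Then $\be=N(P)$, and
\[
D^2F_1(P)=\mathrm{Id}+\frac{L}{\varrho_0}(\be\otimes e_z+e_z\otimes\be).
\]
On $\nabla F_1(P)^\perp$ we have $-D^2g(P)=a\otimes a$. In the orthonormal basis $(\be,\be')$ of the plane spanned by $a$ and $e_z$, these two forms are
\begin{equation}\label{eq: matrices}
D^2F_1(P)=\begin{pmatrix}1+2L^2/\varrho_0^2&\sqrt2L/\varrho_0^2\\ \sqrt2L/\varrho_0^2&1\end{pmatrix},\qquad
-D^2g(P)=\frac1{\varrho_0^2}\begin{pmatrix}2&-\sqrt2L\\-\sqrt2L&L^2\end{pmatrix}.
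\end{equation}
On the orthogonal complement of this plane, $D^2F_1(P)$ is the identity.

\textit{Step 2: Flattening in the normal direction.}
Since $\varrho_0^2>2$, we can choose $\alpha$ with
\begin{equation}\label{eq: alpha}
\frac{2L^2}{\varrho_0^4}<\alpha<\frac{L^2}{\varrho_0^2}.
\end{equation}
Let $\Lambda=1+2L^2/\varrho_0^2-\alpha>0$. The form $D^2F_1(P)-\Lambda\,\be\otimes\be$ is obtained from \eqref{eq: matrices} by replacing the upper left entry by $\alpha$. It is positive definite by the first inequality in \eqref{eq: alpha}.

Write $\hat q=q/\varrho_0$, so that $\nabla\hat q(P)=\be$. Choose a cutoff $0\leq\chi_0\leq1$ with the required symmetries that equals $1$ near $P$. We take its support so close to the four points $(\pm1,\pm1,L,0,0)$ that $D^2F_1-\Lambda\nabla\hat q\otimes\nabla\hat q>0$ on it. Let $\varphi\in C_c^\infty(\R)$ be even, with $\varphi(0)=0$, $\varphi''(0)=1$ and $\varphi''\leq1$. For small $s>0$ define
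\[
F=F_1-\Lambda\,\chi_0\,s^2\varphi(\hat q/s).
\]
Then
\[
D^2F=D^2F_1-\Lambda\chi_0\,\varphi''(\hat q/s)\,\nabla\hat q\otimes\nabla\hat q+O(s),
\]
which is positive definite for small $s$.

The functions $F$ and $F_1$ agree to first order on $\{q=0\}$. Thus $\beta=\nabla q\cdot\nabla F/q$ is smooth where $\varrho>0$, and it equals $2$ where $\varrho\leq\frac12$. This verifies (H1), (H2) and (H3)(b).

By \eqref{eq: matrices}, the restriction of $D^2(F-g)(P)$ to $\nabla F(P)^\perp$ is diagonal in the basis formed by $\be$, $\be'$, $e_t$ and the $w$-directions. Its entries are
\[
\alpha+\frac2{\varrho_0^2},\qquad1+\frac{L^2}{\varrho_0^2},\qquad1,\ \dots,\ 1 .
\]
The first entry is $\beta(P)$ by \eqref{eq: eigenvector}. It is less than $1$ by the second inequality in \eqref{eq: alpha}. So (H4) holds, and the pair is admissible.

\textit{Step 3: Conclusion.}
Let $k=m+2$, and adjoin the coordinate $(t+z)/\sqrt2$ to $x_1$ and the coordinate $(t-z)/\sqrt2$ to $x_2$. In the resulting orthonormal coordinates on $\R^k\times\R^k\times\R^j$ we have $q=\frac12(|x_1|^2-|x_2|^2)$. If $L$ and $s$ are small, then $K=K_m/\sqrt2$ lies between $B_{1-\varepsilon}$ and $B_{1+\varepsilon}$ for all $m$. Theorem \ref{thm: criterion} now gives Theorem \ref{thm: singular}. \qed

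\subsection{Proof of Theorem \ref{thm: hyperplanes}}
Take $\ell=1$ and $v=(v',v_3)\in\R^2\times\R$, so that $n+1=m+4$. Let $\phi$ solve the minimal surface equation on the disc $\{|v'|<3\}$, with boundary values $s\operatorname{Re}(v_1+iv_2)^3$ for a small $s>0$. Then $\phi$ is real-analytic and not affine, and it is $O(s)$ in $C^4$ on $\{|v'|\leq2\}$. By uniqueness, $\phi$ is odd and invariant under rotation by $2\pi/3$. Hence $\phi=O(|v'|^3)$ at the origin.

Define
\[
q=v_3-\phi(v'),\qquad F=\frac12\Bigl(r^2+|v'|^2+\frac12v_3^2-1\Bigr)+q\,\frac{v'\cdot\nabla\phi-\phi/2}{1+|\nabla\phi|^2},\qquad P=(1,0).
\]
For small $s$ we have $D^2F>0$. A direct computation gives $\nabla q\cdot\nabla F=0$ on $\{q=0\}$. Under $v\mapsto-v$, the function $F$ is even and $q$ is odd. Finally $\nabla F(P)=\nabla g(P)$ and $D^2(F-g)(P)=\operatorname{diag}(2,1,1,\frac12)$. Thus $(F,q)$ is admissible, in case (a), with $\lambda=\frac12$. By Theorem \ref{thm: criterion}, for large $m$ the centrally symmetric body $K_m$ has a unique bisector up to complement, with smooth interface $\Sigma_m$.

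The hypersurface $\Sigma_m$ contains the product of $\{|x_1|<\frac12\}$ with $\operatorname{graph}(\phi)\cap\{|v|<\frac12\}$. The second factor is symmetric about the origin and does not lie in a plane. So the convex hull of $\Sigma_m$ contains a ball $B_{c_0}$, with $c_0>0$ independent of $m$. A half-space $H$ disjoint from $\Sigma_m$ is disjoint from this ball.

Let $G=H\cap K_m$. If $x\in G$ and $x'\in-G$, then $|x-x'|\geq2c_0$. Uniform convexity gives $F(\frac12(x+x'))\leq-c$, and hence $\frac12(x+x')\in(1-c)K_m$ for a smaller constant $c$. By the Brunn--Minkowski inequality,
\[
|G|\leq\bigl|\tfrac12G+\tfrac12(-G)\bigr|\leq(1-c)^{n+1}|K_m| .\qquad\qed
\]

\section{Least area and min-max}\label{sec: minmax}

Let $K$ and $\Sigma$ be as in Theorem \ref{thm: singular}. We use two results from the free-boundary theory.
\begin{enumerate}[(A)]
\item Let $\Gamma$ be a locally stable free-boundary minimal hypersurface. If a tangent cone at $y\in\overline\Gamma$ is a multiple of a hyperplane, then $y$ is a regular point. For $y\in K$ this is due to Schoen--Simon \cite{SS}. For $y\in\partial K$ it is proved in \cite[Section 5.3]{BLPS}.
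\item The one-parameter min-max construction of \cite{LZ} and \cite[Theorem 1.8]{BLPS} yields an integral varifold whose mass is the width and whose support is a free-boundary minimal hypersurface. This varifold is almost minimising in small annuli. Its support is therefore stable in a punctured neighbourhood of each point, and hence locally stable.
\end{enumerate}

Let $\Gamma$ be a non-empty free-boundary minimal hypersurface in $K$. Its interior does not touch $\partial K$, by the maximum principle. Its singular set is $\Hcal^{n-1}$-null, so $\Gamma$ is a relative cycle modulo $2$. Hence $\overline\Gamma\cap K$ is the relative boundary of an open set $\Omega\subset K$. For $t>0$ let
\[
\Omega_t=\{x\in K:\dist(x,\Omega)<t\}.
\]
The next lemma is the comparison argument of Heintze--Karcher \cite{HK}.

\begin{lemma}\label{lemma: parallel}
Suppose that $\Gamma$ is locally stable, or that $\Gamma=\Sigma$. Then $\Per(\Omega_t;K)\leq\Hcal^n(\Gamma)$ for all $t>0$. More precisely, the area of any Borel subset of $K\cap\partial\Omega_t$ is at most the area of the set of its nearest points on $\overline\Gamma$.
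\end{lemma}

\begin{proof}
Let $x\in K\setminus\overline\Omega$, let $y\in\overline\Gamma$ be a nearest point of $\overline\Omega$, and put $e=x-y$. Every tangent cone at $y$ lies in $\{z\cdot e\leq0\}$. Recall that a stationary cone contained in a half-space is supported in the bounding hyperplane. Note also that (A) holds trivially for $\Sigma$.

If $y\in K$, it follows from (A) that $y$ is a regular point.

Suppose that $y\in\partial K$. Write $e=e'+\alpha\bn$, where $\bn$ is the inward normal, $e'\perp\bn$ and $\alpha>0$. Reflecting a tangent cone across $T_y\partial K$ gives a stationary cone contained in $\{z\cdot e'\leq-\alpha|z\cdot\bn|\}$. If $e'\neq0$, this cone lies in $\{z\cdot e'=z\cdot\bn=0\}$, which has codimension two. That is impossible. If $e'=0$, the cone is a multiple of $T_y\partial K$. By (A), $\Gamma$ then touches $\partial K$ at a regular interior point, which is also impossible.

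Thus $K\cap\partial\Omega_t$ is covered by the points $y+t\nu(y)$, where $y$ ranges over nearest points, all of which are regular and lie in $K$. At such a point the principal curvatures satisfy $1+t\kappa_i\geq0$ and $\sum\kappa_i=0$. The Jacobian $\prod(1+t\kappa_i)$ is therefore at most $1$, and the area formula concludes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm: minmax}}
Let $\Gamma$ be locally stable. Exchanging the two sides if necessary, assume that $|\Omega|\leq|K|/2$, and put $\Omega_0=\Omega$. There is $t\geq0$ with $|\Omega_t|=|K|/2$. By Theorem \ref{thm: singular} and Lemma \ref{lemma: parallel},
\[
\Hcal^n(\Sigma)\leq\Per(\Omega_t;K)\leq\Hcal^n(\Gamma).
\]
If equality holds, then $\Omega_t$ is one of the two sides of $\Sigma$. If $t>0$, every point of $K\cap\partial\Omega_t$ is touched by a ball that is locally contained in $\Omega_t$. This fails at the origin, because the Simons cone does not lie in a half-space. Hence $t=0$ and $\overline\Gamma=\overline\Sigma$.

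Every sweepout of $K$ contains a slice that bisects the volume, so the width is at least $\Hcal^n(\Sigma)$. For the reverse inequality, consider the sublevel sets of the signed distance to $\Sigma$. They form an $L^1$-continuous path from $\emptyset$ to $K$. By Lemma \ref{lemma: parallel}, applied to both sides of $\Sigma$, their perimeters are at most $\Hcal^n(\Sigma)$.

This path has no concentration of mass. Indeed, as a ball shrinks to a point, the nearest points to that ball accumulate on the intersection of $\overline\Sigma$ with a sphere, which is $\Hcal^n$-null. So the path is an admissible sweepout, and the width equals $\Hcal^n(\Sigma)$.

By (B), the min-max varifold has mass $\Hcal^n(\Sigma)$ and its support is locally stable. By the first part of the proof, it is $\Sigma$ with multiplicity one. \qed

\end{document}
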